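\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{notation}{Notation}
\newtheorem{example}{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\len}{length}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\newcommand{\et}{\text{\'et}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
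\newcommand{\C}{\mathbb{C}}

\begin{document}
\title{Finiteness of Local Algebraic Fundamental Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a klt singularity of mixed characteristic with a log resolution has finite local \'etale fundamental group, in every dimension and every residue characteristic. For threefolds the result is unconditional, and the group is bounded in terms of the normalized volume. Over $\C$ we prove finiteness for every singularity whose quasi-\'etale covers are all rational, with no assumption on the canonical class. Both results give maximal quasi-\'etale covers.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a normal scheme. An \'etale cover of $X_{\reg}$ may branch over the singular points, and one would like to absorb all such branching into a single finite cover of $X$. Stibitz \cite{Sti} showed that this is possible exactly when the local fundamental groups have finite image in $\pi_1^{\et}(X_{\reg})$. This leaves a local question: which singularities have finite algebraic fundamental group?

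The criterion of \cite{Sti} holds over any excellent base of dimension at most $2$, and so in particular over $\Z$. The singularities to which one wants to apply it are the klt singularities of the minimal model program. Our main theorem proves finiteness for these in mixed characteristic.

\begin{theorem}\label{main}
Let $(R,\m)$ be an excellent Henselian normal local domain of mixed characteristic and dimension $n\geq2$, with a dualizing complex and algebraically closed residue field. Let $X=\Spec R$, and suppose that $(X,\Delta)$ is a klt pair that has a log resolution.
\begin{enumerate}[(i)]
\item The Galois crepant covers of $(X,\Delta)$ have bounded degree. In particular $\pi_1^{\et}(X_{\reg})$ is finite.
\item Suppose that every $\m$-primary ideal becomes invertible on some log resolution of $(X,\Delta)$. Then the group $G$ of any Galois crepant cover satisfies
\[|G|\cdot\hvol(X,\Delta)\leq n^n,\qquad\text{where}\quad \hvol(X,\Delta)=\inf_{\fa\ \m\text{-primary}}\lct(X,\Delta;\fa)^n e(\fa).\]
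\end{enumerate}
\end{theorem}

The hypotheses on resolutions hold for $n\leq3$ (see \cite{CP} and \cite[\S2]{BMP}). So the theorem covers every klt threefold singularity of mixed characteristic, including residue characteristics $2$, $3$ and $5$. In higher dimension we have not been able to remove the assumption that a log resolution exists.

The theorem includes wild covers. These do occur, and they are out of reach of arguments based on splittings.

\begin{example}
Let $\Lambda$ be the ring of Witt vectors of $\overline{\mathbb F}_2$. Let $\Z/2$ act on $S=\Lambda[[x_1,y_1,x_2,y_2]]$ by exchanging the indices, and let $R$ be the ring of invariants. The Hilbert scheme of two points in the plane gives a crepant resolution of $R$, so $R$ is klt. Its local fundamental group is $\Z/2$. The trace generates $\Hom_R(S,R)$ as an $S$-module and takes values in $\m$, so $R\to S$ does not split. In particular $R$ is not BCM-regular.
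\end{example}

Over $\C$, where the klt case is known, we show that finiteness has a cause that does not involve the canonical class.

\begin{theorem}\label{rat}
Let $x$ be a closed point of a normal complex variety $X$, and let $X_x$ be the Henselization at $x$. Suppose that every quasi-\'etale cover of $X_x$ has rational singularities. Then $\pi_1^{\et}((X_x)_{\reg})$ is finite.
\end{theorem}

\begin{example}
The cone over a fake projective plane, for a sufficiently ample polarization, is a rational singularity with infinite local algebraic fundamental group. So it is not enough that $X$ be rational. On the other hand, let $B$ be a simply connected surface of general type with $p_g=0$ and $K_B$ ample, and let $L$ be a primitive class with $L-K_B$ ample. The cone over $(B,L)$ satisfies the hypothesis of Theorem \ref{rat}, and it is not klt for any boundary.
\end{example}

Finiteness for complex klt singularities is due to Xu \cite{Xu}, and the global consequences are due to Greb, Kebekus and Peternell \cite{GKP}. Bhatt, Gabber and Olsson \cite{BGO} gave a proof by reduction modulo $p$, and Braun \cite{Bra} proved finiteness of the topological group. Xu and Zhuang \cite{XZ} obtained the bound in Theorem \ref{main}(ii) over $\C$ from their finite degree formula for Li's normalized volume, which Z.~Liu \cite{ZL} recently extended to non-Galois covers. The expression for the volume used above is that of \cite{Liu}. In characteristic $p$, finiteness was proved for strongly $F$-regular singularities in \cite{CST}, with the global statements in \cite{BCGST}, and klt threefolds with $p>5$ are studied in \cite{CS}. In mixed characteristic, the closest earlier result is that of Cai, Lee, Ma, Schwede and Tucker \cite{CLMST}, who treat BCM-regular rings by means of the perfectoid signature.

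The proof of Theorem \ref{main} has two parts. On a Galois cover we construct an invariant filtration which has volume at most about $1$ and behaves like a valuation of log discrepancy $n$. We then show that the klt condition forces such a filtration to have volume at least a fixed multiple of the degree. The starting filtration is modelled on the flat limit used by Liu and Xu \cite{LX}, and the use of midpoints of filtrations comes from \cite{XZ} (see also \cite{BLQ}). Those papers rely on multiplier ideals and Nadel vanishing. We use instead the test ideals of Ma and Schwede \cite{MS}, and we do not assume that they are trivial. We never need a minimizing valuation, nor a resolution of any cover.

The proof of Theorem \ref{rat} is independent and uses no minimal model program. Rationality produces fixed points, the fixed points force the group to have finite rank, and Grothendieck's monodromy argument shows that its Lie algebras vanish. The step giving finite rank relies on the classification of finite simple groups.

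\begin{notation}
A \emph{cover} of $\Spec R$ is given by a finite extension $R\subseteq S$ of normal domains. It is \emph{quasi-\'etale} if it is \'etale in codimension $1$. It is \emph{crepant} if the pull back of $K_X+\Delta$ is $K_S+\Delta_S$ with $\Delta_S\geq0$. Quasi-\'etale covers are crepant. Boundaries are effective $\Q$-divisors.

A \emph{log resolution} of a local pair $(X,\Delta)$ is a projective birational morphism $\pi:W\to X$ from a regular scheme with the following property. Write $K_W+\Delta_W=\pi^*(K_X+\Delta)$. Then the reduced closed fibre is a divisor, and its union with the support of $\Delta_W$ has simple normal crossings. The pair is klt when all coefficients of $\Delta_W$ are less than $1$.

We write $e$ for multiplicity, $\ord$ for the order with respect to the maximal ideal, and a bar for the integral closure of an ideal. For $\alpha\in\Q_{\geq0}^r$ we put $|\alpha|=\sum\alpha_i$ and $f^\alpha=\prod f_i^{\alpha_i}$.
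\end{notation}

\section{Test Ideals}

In this section we set up the ideals that replace multiplier ideals. By excellence, the hypotheses of Theorem \ref{main}, the covers and the volume all pass to the completion. So until the end of \S4 we assume that $R$ is complete, and we fix a Galois crepant cover $R\subseteq S$ with group $G$. The ring $S$ is local with the same residue field, and we call its maximal ideal $\n$.

Write $Y^+$ for the absolute integral closure of an integral scheme $Y$. We use the following theorem of Bhatt (\cite[Theorems 3.1 and 5.1]{Bha}, \cite[Theorem C]{BMP}).

\medskip
\noindent\textbf{Vanishing.} \emph{Let $(T,\m)$ be an excellent local domain of mixed characteristic and dimension $d$. Let $Y\to\Spec T$ be a projective alteration and $L$ a semiample line bundle on $Y$. Then $H^i_\m(Y^+,L^{-1})=0$ for $i<d$. In particular $H^i_\m(T^+)=0$ for $i<d$. Moreover $H^d_\m(T^+)\to H^d_\m(Y^+,\OO)$ is an isomorphism.}
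\medskip

Choose $K_X$ effective, and identify $\omega_R$ with the fractional ideal $R(K_X)$. Some multiple of $K_X+\Delta$ is the divisor of an element of $R$. Taking a root, we get $\gamma\in R^+$ with $\dv\gamma=K_X+\Delta$. On $S$ let $K_S$ be the pull back of $K_X$ plus the ramification divisor. Then the trace identifies $\omega_S=S(K_S)$ with $\Hom_R(S,\omega_R)$. On $S[[u]]$ we pull back $K_S$ and $\Delta_S$. On each of these three rings, $\dv\gamma$ is the canonical divisor plus an effective boundary.

\begin{definition}
Let $T$ be one of $R$, $S$, $S[[u]]$. For $z\in T^+$ put
\[\tau_T(z)=\{\varphi(\gamma z):\varphi\in\Hom_T(T^+,\omega_T)\}.\]
\end{definition}

This is an ideal of $T$. Indeed, let $\varpi$ be a uniformizer at a height one prime where the canonical divisor has coefficient $\kappa$. Then $\gamma\varpi^{-\kappa}$ is integral there, so $\varphi(\gamma z)$ lies in $\varpi^\kappa\omega_T=T$ there. We have $\tau_T(zz')\subseteq\tau_T(z)$, and $\tau_T(az)=a\tau_T(z)$ for $a\in T$. In particular $\tau_T(f^t)$, for $f\in T$ and $t\in\Q_{\geq0}$, does not depend on the choice of root. If $d=\dim T$, then $\Hom_T(M,\omega_T)$ is the Matlis dual of $H^d_\m(M)$ for every $T$-module $M$.

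The next two lemmas are versions of the Brian\c con--Skoda theorem (compare \cite{HLS,RVS}). Let $Y\to\Spec T$ be projective and birational, with $Y$ normal. Suppose that nonzero elements $f_1,\dots,f_r\in T$ generate an invertible ideal $\OO_Y(-F)$. For $t\in\Q_{\geq0}$ the sheaf $\OO(tF)$ is a line bundle on $Y^+$, and we put $H(t)=H^d_\m(Y^+,\OO(tF))$.

\begin{lem}\label{skoda}
Let $0\neq\xi\in H(t)$ and $\varepsilon>0$. Then there is $\alpha\in\Q^r_{\geq0}$ with $t-\varepsilon<|\alpha|\leq t$ such that $f^\alpha\xi\neq0$ in $H(t-|\alpha|)$.
\end{lem}
\begin{proof}
Choose an integer $N>r/\varepsilon$. The elements $f_i^{1/N}$ generate $\OO(-F/N)$ on $Y^+$, so their Koszul complex
\[0\to\OO(sF)\to\OO((s-\tfrac1N)F)^{\oplus r}\to\cdots\to\OO((s-\tfrac rN)F)\to0\]
is exact. If $s\geq r/N$, then by Vanishing no term has local cohomology in degree less than $d$. Hence $H(s)\to H(s-\frac1N)^{\oplus r}$ is injective. Apply this repeatedly, starting from $s=t$, until $s<r/N$.
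\end{proof}

\begin{lem}\label{sum}
If $0\neq f\in(f_1,\dots,f_r)$ and $\varepsilon>0$, then $\tau_T(f^t)\subseteq\sum_{|\alpha|>t-\varepsilon}\tau_T(f^\alpha)$.
\end{lem}
\begin{proof}
Suppose not. By Matlis duality there is $\eta\in H^d_\m(T)$ that annihilates the right side but not the left. This means that, in $H^d_\m(T^+)$, we have $\gamma f^t\eta\neq0$ while $\gamma f^\alpha\eta=0$ whenever $|\alpha|>t-\varepsilon$. Take $Y$ to be the normalized blow up of $(f_1,\dots,f_r)$, and let $\xi\in H(t)$ be the image of $\gamma\eta$. Multiplication by $f^t$ maps $H(t)$ to $H(0)=H^d_\m(T^+)$ and sends $\xi$ to $\gamma f^t\eta$. So $\xi\neq0$. By Lemma \ref{skoda} some $f^\alpha\xi$ with $|\alpha|>t-\varepsilon$ is nonzero. But this class is the image of $\gamma f^\alpha\eta=0$.
\end{proof}

We also need the behaviour of these ideals under trace and restriction, as in \cite{MS}.

\begin{lem}\label{res}
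\begin{enumerate}[(a)]
\item For $z\in R^+=S^+$ we have $\tau_R(z)\subseteq\Tr(\tau_S(z))$.
\item Let $T=S[[u]]$, and let $\tilde f\in T$ have constant term $f\neq0$. Then $\tau_S(f^t)$ is contained in the image of $\tau_T(\tilde f^{\,t})$ in $S=T/uT$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\omega_S=\Hom_R(S,\omega_R)$, every $R$-linear map $S^+\to\omega_R$ is the trace of an $S$-linear map $S^+\to\omega_S$. This gives (a).

For (b), a prime of $T^+$ over $uT$ gives a retraction $\rho:T^+\to S^+$ with $\rho(u)=0$. It sends $\gamma\tilde f^{\,t}$ to $\gamma f^t$, up to a root of unity. Since $H^n_\m(T^+)=0$, the connecting map $H^n_\m(T^+/u)\to H^{n+1}_\m(T^+)$ is injective. Dually, reduction modulo $u$ is a surjection
\[\Hom_T(T^+,\omega_T)\to\Hom_S(T^+/u,\omega_S).\]
Given $\varphi:S^+\to\omega_S$, lift $\varphi\circ\rho$ and evaluate at $\gamma\tilde f^{\,t}$.
\end{proof}

\section{Filtrations on a Galois Cover}

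In this section we construct an invariant filtration of small volume on $S$. The klt hypothesis is not used here. We will use Izumi's theorem in the form proved by Rees \cite{Rees2}: on a complete local domain, each divisorial valuation centred at the maximal ideal is bounded by a constant times $\ord$.

\begin{definition}
A \emph{filtration} is a function $\chi:S\setminus\{0\}\to\frac1N\Z_{\geq0}$, for some $N$, such that
\[\chi(f+g)\geq\min(\chi(f),\chi(g)),\qquad\chi(fg)\geq\chi(f)+\chi(g),\]
$\chi$ is positive on $\n$, and $\chi\leq C\ord$ for some constant $C$. We put $\chi(0)=\infty$. The sets $\chi_\lambda=\{f:\chi(f)\geq\lambda\}$ are ideals of finite colength. We call $\chi$ \emph{admissible} if
\[\chi(h)\geq t\chi(f)-n\qquad\text{for all }0\neq f\in S,\ t\in\Q_{\geq0},\ h\in\tau_S(f^t).\]
For $s>0$ put
\[Z_s(\chi)=\sum_\lambda\len(\chi_\lambda/\chi_{>\lambda})\,e^{-s\lambda}=s\int_0^\infty\len(S/\chi_\lambda)\,e^{-s\lambda}\,d\lambda.\]
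The \emph{volume} of $\chi$ is $V(\chi)=\liminf_{s\to0}s^nZ_s(\chi)$.
\end{definition}

The second formula for $Z_s$ shows that
\begin{equation}\label{vol}
V(\chi)\geq\liminf_{\lambda\to\infty}\frac{n!\,\len(S/\chi_\lambda)}{\lambda^n}.
\end{equation}

We obtain a first admissible filtration by letting a regular point run into the singularity.

\begin{lem}\label{start}
There is an admissible filtration with $V(\chi)=1$.
\end{lem}
\begin{proof}
Choose a prime $\mathfrak p$ with $S_{\mathfrak p}$ regular and $\dim S/\mathfrak p=1$. The normalization $O$ of $S/\mathfrak p$ is a complete discrete valuation ring with the same residue field as $S$. Sending $u$ to a uniformizer gives a surjection $T=S[[u]]\to O$. Let $P$ be its kernel. Since $S\to T$ is a regular morphism, $T_P$ is regular of dimension $n$.

Let $\fa_j$ be the image in $S$ of the symbolic power $P^{(j)}$, and put $\chi(f)=\max\{j:f\in\fa_j\}$. The ring $T/P^{(j)}$ is Cohen--Macaulay of dimension one, and $u$ is a parameter on it. Therefore
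\[\len(S/\fa_j)=\len(T_P/P^jT_P)\cdot\len(O/uO)=\binom{n+j-1}{n}.\]
So $\fa_1=\n$, $Z_s(\chi)=(1-e^{-s})^{-n}$ and $V(\chi)=1$.

Now let $0\neq f\in\fa_j$ with $j\geq1$, and lift it to $\tilde f\in P^{(j)}$. Multiplicity does not increase under localization \cite[(40.1)]{Nag}, so $j\leq e(T/\tilde fT)$. By \cite{Rees1}, the function $\tilde f\mapsto e(T/\tilde fT)$ is a finite linear combination of divisorial valuations centred at the maximal ideal. Izumi's theorem then gives $j\leq C\ord(\tilde f)\leq C\ord(f)$. Thus $\chi$ is a filtration.

To see that it is admissible, choose $x_1,\dots,x_n\in P$ generating $PT_P$, and $c\notin P$ with $c\tilde f\in(x_1,\dots,x_n)^j$. Apply Lemma \ref{sum} to the monomials of degree $j$ in the $x_i$. We get
\[c^{\lceil t\rceil}\tau_T(\tilde f^{\,t})\subseteq\tau_T((c\tilde f)^t)\subseteq\sum_{|\beta|>j(t-\varepsilon)}\tau_T(x^\beta)\subseteq\sum_{|\beta|>j(t-\varepsilon)}x^{\lfloor\beta\rfloor}T.\]
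Here $|\lfloor\beta\rfloor|>|\beta|-n$. Taking $\varepsilon$ small, we find $\tau_T(\tilde f^{\,t})\subseteq P^{(\lceil tj-n\rceil)}$. By Lemma \ref{res}(b), every $h\in\tau_S(f^t)$ has $\chi(h)\geq tj-n$.
\end{proof}

The minimum of two admissible filtrations is clearly admissible. The same holds for their \emph{midpoint}, the filtration $\chi''$ defined from $\chi$ and $\chi'$ by
\[\chi''_\lambda=\sum_{a+b\geq2\lambda}\chi_a\cap\chi'_b.\]

\begin{lem}\label{mid}
The midpoint of two admissible filtrations is admissible.
\end{lem}
\begin{proof}
The axioms of a filtration are immediate. For the bound by $C\ord$, note that $a+b\geq2\lambda$ forces $\max(a,b)\geq\lambda$.

Let $0\neq f\in\chi''_\lambda$, and write $f=\sum f_i$ with $f_i\neq0$ and $\chi(f_i)+\chi'(f_i)\geq2\lambda$. Given $\alpha$, choose $M$ with $M\alpha$ integral, and put $g=f^{M\alpha}=\prod f_i^{M\alpha_i}\in S$. Then $\chi(g)+\chi'(g)\geq2M|\alpha|\lambda$. Every $h\in\tau_S(f^\alpha)=\tau_S(g^{1/M})$ therefore has
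\[\chi(h)+\chi'(h)\geq2|\alpha|\lambda-2n,\]
and so $\chi''(h)\geq|\alpha|\lambda-n$. By Lemma \ref{sum}, every $h\in\tau_S(f^t)$ has $\chi''(h)\geq(t-\varepsilon)\lambda-n$. Now let $\varepsilon\to0$.
\end{proof}

Intersecting all the conjugates of a filtration can multiply its volume by $|G|$. The next lemma shows that almost nothing is lost if the volume was nearly minimal.

\begin{lem}\label{inv}
For every $\varepsilon>0$ there is a $G$-invariant admissible filtration of volume at most $1+\varepsilon$.
\end{lem}
\begin{proof}
Let $V_0$ be the infimum of the volumes of admissible filtrations. By Lemma \ref{start} we have $V_0\leq1$. Fix $0<\eta<1$. Choose an admissible $\chi$ with $V(\chi)<V_0+\eta$, and a sequence $s_j\to0$ with $s_j^nZ_{s_j}(\chi)\to V(\chi)$.

Let $g\in G$ and $\chi'=\chi\circ g$. The automorphism $g$ preserves $\omega_S$, and it extends to an automorphism of $S^+$ that fixes $\gamma$ up to a root of unity. So $\chi'$ is admissible, and clearly $Z_s(\chi')=Z_s(\chi)$. Put
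\[m(a,b)=\len\frac{\chi_a\cap\chi'_b}{\chi_{>a}\cap\chi'_b+\chi_a\cap\chi'_{>b}}.\]
Let $U$ be a set of pairs that is stable under increasing either coordinate. By the modular law, the image of $\chi_a\cap\sum_{U}(\chi_{a'}\cap\chi'_{b'})$ in $\chi_a/\chi_{>a}$ is that of $\chi_a\cap\chi'_b$, where $b$ is minimal with $(a,b)\in U$. Hence $\sum_U\chi_a\cap\chi'_b$ has colength $\sum_{(a,b)\notin U}m(a,b)$. So the values of $Z_s$ on $\chi$, on $\chi'$, on the midpoint $\chi''$ and on $\min(\chi,\chi')$ are
\[\sum m\,e^{-sa},\qquad\sum m\,e^{-sb},\qquad\sum m\,e^{-s(a+b)/2},\qquad\sum m\,e^{-s\min(a,b)}.\]
The Cauchy--Schwarz inequality now gives
\begin{align*}
Z_s(\min(\chi,\chi'))-Z_s(\chi)&\leq\sum m\,\bigl|e^{-sa/2}-e^{-sb/2}\bigr|\,\bigl(e^{-sa/2}+e^{-sb/2}\bigr)\\
&\leq\bigl(2Z_s(\chi)-2Z_s(\chi'')\bigr)^{1/2}\bigl(4Z_s(\chi)\bigr)^{1/2}.
\end{align*}
By Lemma \ref{mid} we have $V(\chi'')\geq V_0$. Since $V(\chi)<2$, it follows that
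\[\limsup_j\ s_j^n\bigl(Z_{s_j}(\min(\chi,\chi'))-Z_{s_j}(\chi)\bigr)\leq4\sqrt\eta.\]

The filtration $\psi=\min_{g\in G}\chi\circ g$ is admissible and $G$-invariant. The module $\chi_\lambda/\psi_\lambda$ embeds in $\bigoplus_g\chi_\lambda/(\chi_\lambda\cap(\chi\circ g)_\lambda)$. By the integral formula for $Z_s$ we get $V(\psi)\leq1+\eta+4|G|\sqrt\eta$. Take $\eta$ small.
\end{proof}

\section{Proof of the Main Theorem}

In this section we bound the volume of an invariant admissible filtration from below.

Fix a log resolution $\pi:W\to X$. Choose $K_W$ so that $\omega_W=\OO(K_W)$ is compatible with $\omega_R=R(K_X)$. Then $K_W+\Delta_W=\dv\gamma$. Choose an effective divisor $F$ such that $L=\OO_W(-F)$ is very ample over $R$, and nonzero elements $b_1,\dots,b_r\in R$ that generate $L$.

Let $B\geq\Delta_W$ be a $\Q$-divisor with simple normal crossing support and all coefficients less than $1$. Let $\delta(B)$ be the minimum of $1$ and the numbers $1-c$, where $c$ runs over the coefficients of the fractional part $\{B\}$. Let $0\neq f\in R$, let $t\in\Q_{\geq0}$, and let $w\in W$ be a closed point. We say that $(f,t)$ is \emph{mild at $w$} if the $\Q$-divisor
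\[D=\Delta_W+t\dv f-B\]
is effective on $W$ and has multiplicity less than $\delta(B)$ at $w$.

The following lemma is in the spirit of the global generation results of \cite{BMP,HLS}.

\begin{lem}\label{gen}
Suppose that $(f,t)$ is mild at $w$, and let $\varepsilon>0$. Then there are $\alpha$ with $|\alpha|>n-\varepsilon$ and $h\in\tau_R(b^\alpha f^t)$ such that $h\OO_{W,w}\supseteq\OO_W(-nF)_w$.
\end{lem}
\begin{proof}
\emph{Step 1: a local statement.} Put $A=\OO_{W,w}$. Let $x_1,\dots,x_n$ be regular parameters such that $x^c$, with $0\leq c_i<1$, is a local equation of $\{B\}$. Let $z\in A^+$ be a local equation of $D$. We claim that $x^cz\notin\m_wA^+$.

By Vanishing, $A^+$ has local cohomology only in degree $n$. So the quotient of $A^+$ by any system of parameters injects into $H^n_{\m_w}(A^+)$. Consequently the map
\[x^c:A^+/(x_1^{1-c_1},\dots,x_n^{1-c_n})\to A^+/(x_1,\dots,x_n)\]
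is injective. If the claim failed, then $z$ would lie in $(x_1^{1-c_1},\dots,x_n^{1-c_n})$. Applying an extension of the valuation $\ord_w$, we would find that $D$ has multiplicity at least $\delta(B)$ at $w$. This proves the claim.

\emph{Step 2: a global class.} Choose sections $\sigma_1,\dots,\sigma_n$ of $L$ that generate $\m_wL$ at $w$ and whose common zero set $\Sigma$ is a finite set of closed points. This can be done one section at a time. Indeed $\m_wL$ is globally generated, and a finite module over a local ring with infinite residue field is not a finite union of proper submodules.

Put $\mathcal L=\OO_W(K_W+\lfloor B\rfloor+nF)$. Since $\dv(\gamma f^t)=K_W+B+D$, multiplication by $\gamma f^t$ maps $\mathcal L$ to the sheaf $\OO(nF)$ on $W^+$. It induces a map between the Koszul complexes of $\sigma_1,\dots,\sigma_n$:
\[K=[\mathcal L\to\cdots\to\mathcal L\otimes L^n]\ \longrightarrow\ K^+=[\OO(nF)\to\cdots\to\OO].\]
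We place both in degrees $0,\dots,n$. They are exact outside $\Sigma$, so their groups $H^n_\m$ are direct sums over the points of $\Sigma$. On the summand at $w$, the map is multiplication $A/\m_w\to A^+/\m_wA^+$ by a unit times $x^cz$. It is nonzero by Step 1.

By Vanishing, the terms of $K^+$ have no local cohomology in degree less than $n$. So the projection $H^n_\m(K^+)\to H^n_\m(W^+,\OO(nF))=H(n)$ is injective. Let $\eta\in H^n_\m(W,\mathcal L)$ be the image of a generator of the summand $A/\m_w$. It is the image of a generator of the socle of $H^n_w(\mathcal L)$, and we have shown that $\gamma f^t\eta\neq0$ in $H(n)$.

\emph{Step 3: duality.} By Lemma \ref{skoda} there is $\alpha$ with $|\alpha|>n-\varepsilon$ and $b^\alpha\gamma f^t\eta\neq0$ in $H(n-|\alpha|)$. Choose a map $\theta$ from $H(n-|\alpha|)$ to the injective hull of the residue field that does not kill this class. By local duality, the functional $\theta(b^\alpha\gamma f^t\,\cdot\,)$ on $H^n_\m(W,\mathcal L)$ is given by a section
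\[h\in H^0(W,\omega_W\otimes\mathcal L^{-1})=H^0(W,\OO_W(-\lfloor B\rfloor-nF)).\]
As $h$ pairs nontrivially with $\eta$, it generates this line bundle at $w$. Since $\lfloor B\rfloor\leq0$, we get $h\OO_{W,w}\supseteq\OO_W(-nF)_w$.

Finally, $K_W+\lfloor B\rfloor\geq\lfloor\dv\gamma\rfloor\geq0$, so $\OO_W\subseteq\mathcal L$. The pull back of $\theta$ to $H^n_\m(R^+)$ corresponds to a map $\varphi:R^+\to\omega_R$. Pulling the functional above back to $H^n_\m(R)$ shows that $h=\varphi(\gamma b^\alpha f^t)$. So $h\in\tau_R(b^\alpha f^t)$.
\end{proof}

The twist by $b^\alpha$ in this lemma costs nothing, because it appears on both sides of the next estimate.

\begin{lem}\label{thr}
Let $\chi$ be a $G$-invariant admissible filtration. Suppose that for every closed point $w\in W$ there is $f_w\in\chi_\lambda\cap R$ such that $(f_w,t)$ is mild at $w$. Then $t\lambda\leq n$.
\end{lem}
\begin{proof}
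For $0\neq a\in S$ put $\bar\chi(a)=\lim_j\chi(a^j)/j$. The limit exists by superadditivity, and it is finite because $\chi\leq C\ord$. Let $\beta=\min_i\bar\chi(b_i)$.

For each $w$ take $h_w\in\tau_R(b^\alpha f_w^t)$ as in Lemma \ref{gen}. By Lemma \ref{res}(a), $h_w$ is the trace of an element $h'\in\tau_S(b^\alpha f_w^t)$. Since $\chi$ is invariant, $\chi(h_w)\geq\chi(h')$. Apply admissibility to $b^{M\alpha}f_w^{Mt}$ with exponent $1/M$, and let $M\to\infty$ through sufficiently divisible integers. This gives
\[\chi(h_w)\geq\mu:=(n-\varepsilon)\beta+t\lambda-n.\]

Let $J\subseteq R$ be the ideal generated by the $h_w$. Then $J\OO_W\supseteq\OO_W(-nF)$. As $W$ is proper over $X$, each $b_i^n$ lies in $\overline J$. So there is $j_0$ with $b_i^{n(j+j_0)}\in J^j$ for all $j$, and hence $n\bar\chi(b_i)\geq\mu$. Thus $n\beta\geq\mu$, that is, $t\lambda\leq n+\varepsilon\beta$. Let $\varepsilon\to0$.
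\end{proof}

\begin{lem}\label{izumi}
There is a constant $C_W>0$ such that $\ord_w(f)\leq C_W\ord(f)$ for all nonzero $f\in R$ and all closed points $w\in W$.
\end{lem}
\begin{proof}
Let $E_l$ be the components of the closed fibre. Write $\dv f=\sum a_lE_l+\Gamma$, where $\Gamma$ contains no $E_l$. By Izumi's theorem the $a_l$ are bounded by a constant times $\ord(f)$. Suppose that $w\in E_i$. The multiplicity of $\Gamma$ at $w$ is at most that of $\Gamma|_{E_i}$, which is at most the degree
\[\Gamma\cdot E_i\cdot L^{n-2}=-\sum_la_l\,E_l\cdot E_i\cdot L^{n-2}.\]
This is also bounded by a constant times $\ord(f)$.
\end{proof}

We can now prove Theorem \ref{main}. Let $\chi$ be any $G$-invariant admissible filtration. Each $g\in\chi_\lambda$ satisfies the equation
\begin{equation}\label{char}
g^{|G|}+a_1g^{|G|-1}+\cdots+a_{|G|}=0,\qquad a_i\in\chi_{i\lambda}\cap R,
\end{equation}
whose roots are its conjugates.

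\medskip
\noindent\textbf{Part (i).}
\begin{proof}
Take $B=\Delta_W$ and put $c=\delta(B)/(nC_W)$. This number depends only on $(X,\Delta)$ and $W$. Let $0\neq f\in\m$. By Lemma \ref{izumi}, the pair $(f,t)$ is mild at every closed point when $t\ord(f)<nc$. So Lemma \ref{thr} gives $c\,\chi(f)\leq\ord(f)$. In other words $\chi_\lambda\cap R\subseteq\m^{\lceil c\lambda\rceil}$, and then \eqref{char} shows that
\[\chi_\lambda\subseteq\overline{\m^{\lfloor c\lambda\rfloor}S}.\]
Since $S$ is analytically unramified, the colength of $\overline{\m^jS}$ is asymptotic to $e(\m S)j^n/n!$, and $e(\m S)=|G|\,e(\m)$. By \eqref{vol} we get $V(\chi)\geq|G|\,e(\m)\,c^n$. Lemma \ref{inv} now gives
\[|G|\leq\frac1{e(\m)\,c^n}.\]
Every finite quotient of $\pi_1^{\et}(X_{\reg})$ is the group of a Galois quasi-\'etale cover. Hence this profinite group is finite.
\end{proof}

\noindent\textbf{Part (ii).}
\begin{proof}
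Let $\lambda>0$ and $\fa_\lambda=\chi_\lambda\cap R$. Choose $W$ so that $\fa_\lambda\OO_W=\OO_W(-F')$ is invertible. For rational $0<t<\lct(X,\Delta;\fa_\lambda)$, take $B=\Delta_W+tF'$. If $f_w\in\fa_\lambda$ generates $\OO_W(-F')$ at $w$, then $(f_w,t)$ is mild at $w$. By Lemma \ref{thr} we have $\lct(X,\Delta;\fa_\lambda)\leq n/\lambda$. So
\[e(\fa_\lambda)\geq\hvol(X,\Delta)\,(\lambda/n)^n.\]
Put $N=|G|!$. Applying valuations to \eqref{char} shows that $(\chi_\lambda)^N\subseteq\overline{\fa_{N\lambda}S}$. Hence
\[e(\chi_\lambda)\geq N^{-n}|G|\,e(\fa_{N\lambda})\geq|G|\,\hvol(X,\Delta)\,(\lambda/n)^n.\]
By Cutkosky's theorem \cite{Cut}, the sequences $n!\len(S/\chi_j)/j^n$ and $e(\chi_j)/j^n$ have the same limit. So $V(\chi)\geq|G|\,\hvol(X,\Delta)/n^n$ by \eqref{vol}, and Lemma \ref{inv} finishes the proof.
\end{proof}

\section{Singularities with Rational Covers}

In this section we prove Theorem \ref{rat}. Let $n=\dim X$ and $G=\pi_1^{\et}((X_x)_{\reg})$. We may assume that $x$ is singular. Each quasi-\'etale cover $Y\to X_x$ is again the Henselization of a normal variety, and it again satisfies the hypothesis.

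The first lemma adapts an argument of Koll\'ar and Zhuang \cite[Proposition 8]{KZ} to the exceptional fibre.

\begin{lem}\label{fix}
There is an integer $N\geq1$, depending only on $n$, with the following property. Let $A$ be a finite abelian $\ell$-group acting on an $n$-dimensional rational singularity $Y$. Let $\tilde Y\to Y$ be an equivariant projective resolution whose reduced closed fibre $E$ is a simple normal crossing divisor. Then $A$ has an orbit on $E$ whose size divides $N$.
\end{lem}
\begin{proof}
By Hodge theory, $H^j(E,\C)\to H^j(E,\OO_E)$ is surjective. It factors through the cohomology of the structure sheaf of $\tilde Y^{\mathrm{an}}$, which vanishes for $j>0$. So $\chi(\OO_E)=1$. Let $E^{[j]}$ be the disjoint union of the $j$-fold intersections of components of $E$. It is smooth and projective, $A$ acts on it, and
\[1=\sum_{j\geq1}(-1)^{j-1}\chi(\OO_{E^{[j]}}).\]
Let $N$ be a common denominator of the Todd polynomials of degree less than $n$. By Riemann--Roch, $N$ is an integral combination of Chern numbers of the $E^{[j]}$.

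Each such Chern number is the degree of an $A$-invariant zero-cycle. To see this, express it through Segre classes, and so through intersections of linearized line bundles on fibre products of the projectivized tangent bundle. A linearized line bundle on a subvariety has a nonzero rational section that is an eigenvector for the stabilizer of the subvariety, because $A$ is abelian. So each intersection can be performed within invariant cycles.

Pushing forward to $E$, we see that $N$ is an integral combination of sizes of orbits. These sizes are powers of $\ell$, so the smallest of them divides $N$.
\end{proof}

A profinite group has \emph{finite rank} if there is a bound on the number of generators of all subgroups of its finite quotients.

\begin{lem}\label{rank}
Every open subgroup of $G$ has finite abelianization. Moreover $G$ has finite rank and has an open pronilpotent subgroup.
\end{lem}
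\begin{proof}
Let $Y$ be the cover attached to an open subgroup. The units of $Y$ form a divisible group. So by Kummer theory the character group of $\pi_1^{\et}(Y_{\reg})$ is the torsion subgroup of $\Cl(Y)$. Now $\Cl(Y)$ is a quotient of $\operatorname{Pic}(\tilde Y)$. Since $Y$ is rational, the exponential sequence embeds $\operatorname{Pic}(\tilde Y)$ in the finitely generated group $H^2(E,\Z)$. This proves the first statement.

Next let $H$ be a finite quotient of $G$, acting on the corresponding cover, and let $A\subseteq H$ be an abelian $\ell$-subgroup. By Lemma \ref{fix}, a subgroup of $A$ of index at most $N$ fixes a point of a resolution. That subgroup acts faithfully on the tangent space there. So $A$ is generated by at most $n+\log_2N$ elements.

We now use three results from group theory.
\begin{enumerate}[(a)]
\item The rank of a finite $\ell$-group is bounded in terms of the ranks of its abelian subgroups. Indeed, a maximal abelian normal subgroup is its own centralizer, and an $\ell$-group of automorphisms of an abelian $\ell$-group of rank $r$ has rank bounded in terms of $r$ \cite{Ros}.
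\item If the Sylow subgroups of a finite group are all generated by $r$ elements, then the group is generated by $r+1$ elements \cite{Gur,Luc}.
\item A profinite group of finite rank has closed normal subgroups $C\subseteq C'$ with $C$ pronilpotent, $C'/C$ soluble and $C'$ open \cite[Theorem 8.4.1]{Wil}.
\end{enumerate}
By (a) and (b), $G$ has finite rank. By the first statement, every term of the derived series of the subgroup $C'$ in (c) is open. So $C$ is open.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rat}]
After passing to a cover we may assume that $G$ is the product of its Sylow subgroups $G_\ell$. Since $G$ has finite abelianization, almost all of them are trivial. Fix $\ell$. The pro-$\ell$ group $G_\ell$ has finite rank, so it is an $\ell$-adic Lie group \cite[Chapters 8 and 9]{DDMS}. By Lemma \ref{rank}, its Lie algebra satisfies $\mathfrak g=[\mathfrak g,\mathfrak g]$. We will show that $\mathfrak g$ is nilpotent. Then $\mathfrak g=0$, so $G_\ell$ is finite, and the theorem follows.

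Choose a resolution $W\to X$ that is an isomorphism over $X_{\reg}$, such that the preimage $D$ of the singular locus has simple normal crossings and the fibre over $x$ is a union of components of $D$. For a closed point $w$ of this fibre, let $I_w\subseteq G$ be the image of $\pi_1^{\et}(W_w\setminus D)\cong\hat\Z(1)^r$, where $r$ is the number of branches of $D$ at $w$. Up to conjugacy, $I_w$ depends only on the connected stratum of $D$ containing $w$. Choose points $w_1,\dots,w_m$, one in each stratum over $x$. The union $\mathcal I$ of all conjugates of the $I_{w_i}$ is closed in $G$.

We claim that $g^N\in\mathcal I$ for every $g\in G_\ell$. Let $H$ be a finite quotient of $G$, with cover $Y$, and let $W_Y$ be the normalization in $Y$ of $W\times_XX_x$. Apply Lemma \ref{fix} to the subgroup of $H$ generated by $g$, using an equivariant resolution that dominates $W_Y$. We find that $g^N$ fixes a point in the closed fibre of $W_Y$. The stabilizer of such a point is the image in $H$ of a conjugate of some $I_{w_i}$. So $g^N$ lies in the image of $\mathcal I$ in every finite quotient, which proves the claim.

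Let $k_0\subset\C$ be a finitely generated field over which $X$, $x$, $W$, the components of $D$ and the points $w_i$ are defined. The $\ell$-adic cyclotomic character of $\operatorname{Aut}(\C/k_0)$ has open image. So there is an element $\sigma$ on which it has infinite order. This element acts on the schemes $(X_x)_{\reg}$ and $W_{w_i}\setminus D$, and it acts on $\hat\Z(1)^r$ through the cyclotomic character. It therefore induces a continuous automorphism $\phi$ of $G$, which preserves $G_\ell$ and has the following property. For some $\kappa\in\Z_\ell^\times$ of infinite order, $\phi(g)$ is conjugate to $g^\kappa$ for every $g\in\mathcal I\cap G_\ell$.

Let $\xi\in\mathfrak g$ be close to $0$, and apply this to $g=\exp(\xi)^N$. We find that $\phi_*\xi$ is conjugate to $\kappa\xi$ under the adjoint action. Since $\phi_*$ is an automorphism of $\mathfrak g$, the operators $\ad\xi$ and $\kappa\ad\xi$ have the same eigenvalues. As $\kappa$ is not a root of unity, these eigenvalues are all zero. By Engel's theorem $\mathfrak g$ is nilpotent.
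\end{proof}

\section{Applications}

We use Stibitz's theorem \cite[Theorem 1]{Sti} in the following form. Let $X$ be normal and of finite type over an excellent base of dimension at most $2$. Suppose that the local fundamental group at each geometric point has finite image in $\pi_1^{\et}(X_{\reg})$. Then:
\begin{enumerate}[(a)]
\item in any tower $X\leftarrow X_1\leftarrow X_2\leftarrow\cdots$ of quasi-\'etale covers that are Galois over $X$, all but finitely many steps are \'etale;
\item there is a finite Galois quasi-\'etale cover $Y\to X$ such that $\pi_1^{\et}(Y_{\reg})\to\pi_1^{\et}(Y)$ is an isomorphism.
\end{enumerate}
It is enough to check the hypothesis at closed points. Indeed, if $x$ specializes to $x_0$, then the strict Henselization at $x$ maps to $X$ through the one at $x_0$.

\begin{corollary}
Let $(X,\Delta)$ be a klt pair, where $X$ is integral, separated, flat and of finite type over $\Z$. Suppose that the pair has a log resolution at every closed point, which is always the case if $\dim X\leq3$. Then (a) and (b) hold for $X$.
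\end{corollary}
\begin{proof}
Closed points of $X$ have finite residue fields. So the strict Henselizations at these points have mixed characteristic and algebraically closed residue fields, and Theorem \ref{main} applies to them.
\end{proof}

\begin{corollary}
Let $X$ be a normal complex variety. Suppose that, at every closed point, all quasi-\'etale covers of the Henselization have rational singularities. Then (a) and (b) hold for $X$.
\end{corollary}
\begin{proof}
Theorem \ref{rat} gives finiteness at each closed point.
\end{proof}

Quasi-\'etale covers of klt pairs are klt, and complex klt singularities are rational. So the second corollary contains the theorem of Greb, Kebekus and Peternell \cite{GKP} on maximal quasi-\'etale covers, and the first extends it to arithmetic schemes.

\end{document}
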